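\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\def\arxiv#1{\href{http://arxiv.org/abs/#1}{\tt arXiv:#1}}
\newcommand{\BC}{\mathbb C}\newcommand{\BA}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bO}{\mathbf O}\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newcommand{\bn}{\mathbf n}
\newcommand{\CA}{\mathcal A}\newcommand{\CalD}{\mathcal D}\newcommand{\CF}{\mathcal F}
\newcommand{\CP}{\mathcal P}\newcommand{\CS}{\mathcal S}
\newcommand{\sG}{\mathsf G}\newcommand{\sg}{\mathsf g}
\newcommand{\fg}{\mathfrak g}\newcommand{\fq}{\mathfrak q}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}\newcommand{\fk}{\mathfrak k}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fso}{\mathfrak{so}}
\newcommand{\osp}{\mathfrak{osp}}\newcommand{\oK}{\overline K}
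\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sat}{Sat}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\FM}{FM}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\begin{document}
\title{Hyperspherical equivariant slices and the Gaiotto conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gaiotto conjecture at generic level for the hyperspherical equivariant slices with even nilpotent element. This includes the quantum supergroups of $\osp(2m|2n)$ for all $m,n$, and of $D(2,1;\alpha)$. The proof is uniform: it constructs the dual Lie superalgebra from the slice.
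\end{abstract}
\maketitle

\section{Introduction}

\subsection{Equivariant slices}
Let $G$ be a complex reductive group, $e\in\fg$ a nilpotent element, $S_e$ its Slodowy slice, and $Q$ its reductive centralizer. Finkelberg and Ukraintsev~\cite{FU} determined when the $G\times Q$-variety $G\times S_e$ is hyperspherical in the sense of~\cite{BSV}. Apart from two extreme cases, their list matches Kac's list of basic classical Lie superalgebras, the even part being Langlands dual to $G\times Q$. This match comes from comparing two classifications. One would like a construction that produces the superalgebra from the slice, as the geometric Satake equivalence produces the dual group.

\subsection{The Gaiotto conjecture}
Put $\bO=\BC[\![t]\!]$ and $\bF=\BC(\!(t)\!)$. An even nilpotent $e$ defines a unipotent subgroup $U\subset G$ and a character $\chi$ of $U(\bF)$. Consider the $q$-twisted sheaves on the affine Grassmannian $\Gr=\Gr_G$ that are $(Q(\bO)\ltimes U(\bF),\chi)$-equivariant. Gaiotto conjectured that they form the derived category of representations of the corresponding quantum supergroup, compatibly with the $t$-structures and the braided tensor structures; see~\cite{BFGT,BFT1,BFT2}.

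For generic $q$ this was proved for $\GL(N-1|N)$ in~\cite{BFT0}, for $\GL(M|N)$ in~\cite{TY1}, and for $\mathrm F(4)$ in~\cite{FTY}. According to~\cite{TY2}, the method of~\cite{BFT0} also applies to $\osp(2n|2n)$ and $\osp(2n|2n-2)$. The paper~\cite{TY2} itself treats an Iwahori analogue. These proofs compare both sides with factorizable sheaves. The spherical cases are handled one at a time, and the lack of a uniform argument is stressed in~\cite[\S1.2]{FTY}.

\subsection{Results}
We prove the conjecture at generic level for every row of Table~\ref{tab}; see Theorem~\ref{main} and Corollary~\ref{numerical}. These are the slices with even $e$ in~\cite[Table~1]{FU}. As in that table, when $e=0$ the group $Q$ is the Gelfand--Tsetlin subgroup. Rows 2--4 cover all of $\osp(2m|2n)$ and the family $D(2,1;\alpha)$, while rows 1 and 5 recover known results.

\begin{table}[h]
\centering\small
\begin{tabular}{c|c|c|c|c|c}
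 & $G$ & Jordan type of $e$ & $Q$ & $\sg$ & range\\ \hline
1 & $\PGL_N$ & $(N-M,1^M)$ & $\GL_M$ & $\fsl(N|M)$ & $0<M<N$,\\
 & & & & & $N-M$ odd\\ \hline
2 & $\SO_{2n+1}$ & $(2n+1-2m,1^{2m})$ & $\SO_{2m}$ & $\osp(2m|2n)$ & $0<m\leq n$\\ \hline
3 & $\SO_{2n}$ & $(2n-1-2m,1^{2m+1})$ & $\SO_{2m+1}$ & $\osp(2n|2m)$ & $0<m<n$,\\
 & & & & & $n>2$\\ \hline
4 & $\SO_4$ & $(1^4)$ & $\SO_3$ & $D(2,1;\alpha)$ & \\ \hline
5 & $\mathrm{PSp}_6$ & $(3,3)$ & $\PGL_2$ & $\mathfrak f(4)$ &
\end{tabular}
\medskip
\caption{Even slices and their dual superalgebras}\label{tab}
\end{table}

The superalgebra is not an input of the proof. From two geometric properties of the slice we construct a supergroup with even part $G^\vee\times Q^\vee$ and a nondegenerate invariant form. Kac's classification is used only afterwards, to name it. This explains the match found in~\cite{FU} for these rows. We do not treat roots of unity, nor non-even nilpotents; in particular, we do not treat $\osp(2m+1|2n)$ and $\fg(3)$.

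\subsection{Method}
We let $q=e^{\hbar/2}$ be formal. At $\hbar=0$ all the simple objects come from the Satake category, so the pure braid groups act pro-unipotently. A Drinfeld associator then turns fusion into a symmetric tensor product, and Tannaka duality gives a supergroup. The logarithm of the squared braiding is its Casimir tensor.

Deformation from level zero was used in~\cite{FTY} to prove rigidity. The passage from braided to symmetric categories is due to Drinfeld~\cite{D2}; see also~\cite{BN,EK}. The Tannakian arguments follow~\cite{MV,GN}. The compact approximations to $U(\bF)$ come from~\cite{MW,R}.

\section{The Gaiotto category}

\subsection{Generalities}
Fix a row of Table~\ref{tab}, an $\fsl_2$-triple $(e,h,f)$ centralized by $Q$, and a nondegenerate invariant form $(-,-)$ on $\fg$, say the Killing form. The cocharacter $\gamma=-h/2$ defines a grading $\fg=\bigoplus\fg_j$ with $e\in\fg_{-1}$. Let $P=LU$ be the parabolic with $\fl=\fg_0$ and $\fu=\fg_{>0}$. Put $\chi(\exp y)=\Res(e,y)\,dt$ for $y\in\fu(\bF)$. We embed $H=Q\ltimes U$ in $\bG=G\times Q$ by $gu\mapsto(gu,g)$.

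Up to isogeny and central tori, $Q\subset L$ is $\GL_M\subset\GL_{M+1}$ or $\SO_k\subset\SO_{k+1}$; in row 5 it is $\SO_3\subset\SO_4$. Until \S\ref{naming} we use only two classical properties of these pairs:
\begin{enumerate}
\item[(A)] $Q$ has a free open orbit in the flag variety of $L\times Q$.
\item[(B)] $\BC[\fl]^Q$ is generated by $\BC[\fl]^L$ and $\BC[\fq]^Q$.
\end{enumerate}
By (A), there is a Borel subgroup $B\subset\bG$ containing the opposite radical $U^-$ such that $HB$ is open and $H\cap B=1$. We call the roots of $B$ \emph{negative}. Let $T\subset B\cap(L\times Q)$ be a maximal torus, $\Lambda$ its coweight lattice, and $\Lambda^+$ the dominant cone. Let $V_\lambda$ be the irreducible $\bG^\vee$-modules, and let $z=(2\rho_\bG)(-1)\in T^\vee$. For a supergroup containing $z$, the notation $\Rep(-,z)$ means the finite-dimensional supermodules on which $z$ acts as the parity operator.

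\subsubsection{Twisting}
Let $R=\BC[\![\hbar]\!]$ and $K=\BC(\!(\hbar)\!)$. Our sheaves have coefficients in $k=R$, $K$, $\oK$ or $\BC=R/\hbar$. Let $\kappa_G=\sum a_i\kappa_i$, where $a_i\in\BC$ and the $\kappa_i$ are the Killing forms of the simple factors of $\fg$. We assume that the \emph{level}
\[\kappa=\kappa_G\oplus(-\kappa_G|_\fq)\]
is nondegenerate on $\fg\oplus\fq$. All sheaves are twisted, with monodromy $e^{a_i\hbar}$ along the determinant line bundle of the $i$-th simple factor.

The signs are normalized as follows. Along the section $(t-x_1)^\lambda(t-x_2)^\mu$ of the Beilinson--Drinfeld Grassmannian of $G$, factorization trivializes the twisting for $x_1\ne x_2$. This trivialization has monodromy $e^{\hbar\kappa_G(\lambda,\mu)}$ around the diagonal.

The twisting is $G(\bO)$-equivariant, and is uniquely equivariant for any pro-unipotent subgroup of $G(\bF)$. Under the identification $Q(\bO)\backslash\Gr=Q(\bF)\backslash\Gr_\bG$ it corresponds to the twisting of level $\kappa$ on $\Gr_\bG$.

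\subsubsection{Compact approximations}
Let $I$ be a finite set and $\Gr_I\to\BC^I$ the Beilinson--Drinfeld Grassmannian. For $x\in\BC^I$, let $\bO_x\subset\bF_x$ be the functions on the formal neighbourhood of $\{x_i\}$ and on the punctured one. For $\bn\in\mathbb Z_{>0}^I$ put $p=\prod(t-x_i)^{n_i}$ and
\[\fc_\bn=\bigoplus_jp^{1-2j}\fg_j(\bO_x),\qquad C_\bn=\exp\fc_\bn,\qquad J_\bn=Q(\bO_x)C_\bn.\]
Thus $C_\bn$ is the congruence subgroup of level $p$, conjugated by $p^{-2\gamma}$. We have $[\fc_\bn,\fc_\bn]\subset p\fc_\bn$. Hence the formula for $\chi$, with the sum of residues, defines a character of $J_\bn$ trivial on $Q(\bO_x)$.

Write $C_\bn=U_\bn P^-_\bn$, where the two factors correspond to $j>0$ and $j\leq0$. As $\bn$ grows, the groups $U_\bn$ exhaust $U(\bF_x)$ and the groups $P_\bn^-$ shrink to $1$. Put $d_\bn=\dim U_\bn/U(\bO_x)$.

\subsubsection{The Kirillov model}\label{kirillov}
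We replace the exponential sheaf by the Kirillov model~\cite[Appendix~A]{GL}. Let $J_\bn$ act on $\BA^1$ by translations through $\chi$. Let $\Gm$ act on $\Gr_I$ through $\gamma$, and on $\BA^1$ with weight one.

For a semialgebraic space $\Xi\to\BC^I$, take the $J_\bn\rtimes\Gm$-equivariant bounded constructible derived category of $\Gr_\Xi\times\BA^1$, with finite-dimensional supports. Let $\CalD_\bn(\Xi)$ be its quotient by the complexes pulled back from $\Gr_\Xi$. It is equivalent to the full subcategory killed by $!$-pushforward along $\BA^1$. For the single point $x=0$ we use algebraically constructible complexes and write $\CalD_n$. This category inherits the perverse $t$-structure. External products $\boxtimes$ include the $!$-pushforward along the addition of $\BA^1$.

We use three standard properties of this model.
\begin{enumerate}
\item If $\chi$ is nontrivial on the stabilizer of $y$, every object vanishes at $y$, since it is constant on $\{y\}\times\BA^1$.
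\item If $\chi$ is trivial on the stabilizer and $\Gm$ fixes $y$, the category on the orbit of $y$ is the twisted derived category of a point, equivariant for the stabilizer. This follows from the Fourier--Sato transform on $\BA^1$. In particular we may speak of stalks at $y$.
\item Two $\Gm$-equivariant vector bundles with a perfect pairing of weight one are related by a Fourier transform, whose kernel is translation of $\BA^1$ by the pairing. The usual computation of the composed kernel shows that it is an equivalence. On algebraically constructible complexes it is $t$-exact, since both it and its inverse are left exact by Artin vanishing.
\end{enumerate}

Let $\Av$ denote $!$-averaging over $U_\bn$, the left adjoint of forgetting the equivariance. It gives functors $\CalD_n\to\CalD_{n+1}$. For $n\gg0$ it also sends any bounded $Q(\bO)\times\Gm$-equivariant complex to $\CalD_n$, because $P_n^-$ then acts trivially on its support.

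\begin{defn}
The Gaiotto category is $\CalD(k)=\varinjlim\CalD_n$. Its heart $\CP(k)$ consists of the objects $F\in\CalD_n$, $n\gg0$, such that $F[-d_n]$ is perverse.
\end{defn}

Thus $\CalD(k)$ consists of the $(U(\bF),\chi)$-averages of bounded $Q(\bO)$-equivariant complexes. It is the Betti form of the category of locally compact objects in~\cite[\S1.1]{FTY}. The $t$-structure is justified in Lemma~\ref{exchange}. The fusion product $\star$ is defined by nearby cycles in \S\ref{fusion}.

Let $\sG$ be a supergroup with even part $\bG^\vee$ and basic classical Lie superalgebra $\sg$, whose invariant form induces $\kappa$ on the weights. Let $\Rep_q(\sG)$, for $q=e^{\hbar/2}$, be the category of finite-dimensional $\Lambda$-graded modules over the Drinfeld--Jimbo superalgebra $U_q(\sg)$ over $\oK$, with parity given by $z$. (Taking sheaves of super vector spaces would give both parities.)

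\begin{thm}\label{main}
For every row of Table~\ref{tab} and every nondegenerate level $\kappa$, there is such a supergroup $\sG$, with the Lie superalgebra $\sg$ shown in the table, for which the following hold. In row 4, $\alpha=a_2/a_1$.

\textup{(1)} There is a braided tensor equivalence $(\CP(\oK),\star)\simeq\Rep_q(\sG)$.

\textup{(2)} It extends to a $t$-exact braided tensor equivalence $\CalD(\oK)\simeq D^b\Rep_q(\sG)$.
\end{thm}

\begin{cor}\label{numerical}
The same holds for sheaves of complex vector spaces and any transcendental $q\in\BC$. In row 4 it also holds for any algebraically independent pair $(q,q^\alpha)$.
\end{cor}

\begin{proof}
Both sides depend only on the coefficient field and its elements $e^{a_i\hbar/2}$. Take $a_i=1$, or $(a_1,a_2)=(1,\alpha)$ with $\alpha$ irrational. Then choose a field isomorphism $\oK\simeq\BC$ sending these elements to the given numbers.
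\end{proof}

The rest of the paper proves Theorem~\ref{main}. We describe the simple objects in this section, construct the fusion product in \S\ref{sec:fusion}, and find the supergroup in \S\ref{sec:super}.

\subsection{Averaging}

\begin{lemma}\label{exchange}
There is $n_0$ such that, for $n_0\leq n_i\leq n_i'$, the functor $\Av\colon\CalD_\bn(\Xi)\to\CalD_{\bn'}(\Xi)$ is fully faithful and commutes with $g^*$ and $g_*$ for maps $g$ of bases. The functor $\Av[d_n-d_{n'}]\colon\CalD_n\to\CalD_{n'}$ is $t$-exact and preserves simple objects.
\end{lemma}

\begin{proof}
It suffices to raise one $n_i$ by one, so that $p'=p\,(t-x_i)$. Write $\fc,\fc'$ for the two Lie algebras. We have $\fc+\fc'\subset(t-x_i)^{-c}(\fc\cap\fc')$ for a constant $c$ depending only on the grading. So $[\fc+\fc',\fc+\fc']\subset\fc\cap\fc'$ once $n_0>3c$. Then $CC'$ is a pro-unipotent group, and its quotient by $C\cap C'$ is the vector bundle $A\oplus A'$, where
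\[A=\bigoplus_{j\geq1}\fg_{1-j}\otimes\frac{p^{2j-1}\bO_x}{p'^{\,2j-1}\bO_x},\qquad
A'=\bigoplus_{j\geq1}\fg_j\otimes\frac{p'^{\,1-2j}\bO_x}{p^{1-2j}\bO_x}.\]
Since $\ad e$ is injective on $\fu$, the pairing $\Res(e,[y',y])\,dt$ gives an embedding of vector bundles $\iota\colon A'\to A^*$.

The actions of $\exp y$ and $\exp y'$ on $\Gr_\Xi\times\BA^1$ commute up to $C\cap C'$ and translation by this pairing. Let $a^\dagger$ and $a'^\dagger$ be the pullbacks along the action maps of $\exp A$ and $\exp A'$, shifted by the ranks. Up to a sign in the kernel, we obtain
\[a^\dagger\Av F[d_\bn-d_{\bn'}]\simeq\operatorname{Four}(\iota_*a'^\dagger F).\]
The functors $a^\dagger,a'^\dagger,\iota_*,\operatorname{Four}$ are fully faithful, $t$-exact, preserve simple objects, and commute with $g^*$ and $g_*$. For $\operatorname{Four}$ and $g_*$ this holds because an equivalence commuting with $g^*$ commutes with its right adjoint. The lemma follows, since each assertion can be checked after forgetting the $Q(\bO_x)$-equivariance. For full faithfulness, one checks that the unit of the adjunction with $*$-averaging over $A$ is invertible.
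\end{proof}

\subsection{Orbits}
The variety $H\backslash\bG\simeq U\backslash G$ is quasi-affine. Let $\Gamma$ be the monoid of dominant weights $\omega$ such that the irreducible $\bG$-module $E_\omega$, with $B$-eigenvector $v_\omega$ of weight $-\omega$, has a nonzero $H$-invariant functional $\varphi_\omega$. Then $\varphi_\omega(v_\omega)\neq0$. Since $B$ acts freely on the open orbit, $\Gamma$ generates the weight lattice.

Choose a generic $\xi$ in the real cone spanned by $\Gamma$. We order $\Lambda$ totally by the values $\langle\xi,\lambda\rangle$. Positive coroots are positive in this order. For $\lambda=(\lambda',\lambda'')\in\Lambda$ put $x_\lambda=t^{-\lambda''}t^{\lambda'}\in\Gr$. This point corresponds to $t^\lambda\in\Gr_\bG$.

\begin{lemma}\label{orbits}
\textup{(1)} Every $Q(\bO)$-orbit in $\Gr_L$ contains a point $x_\lambda$ with $\lambda$ dominant for $L\times Q$. The character $\chi$ is trivial on its stabilizer in $U(\bF)$ if and only if $\lambda\in\Lambda^+$.

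\textup{(2)} For $\lambda\in\Lambda^+$ there is a closed $H(\bF)$-stable subset of $\Gr_\bG$ that contains $\overline{\Gr}{}^\lambda_\bG$ and no $t^\mu$ with $\mu\in\Lambda^+$, $\mu>\lambda$.

\textup{(3)} If $\lambda\in\Lambda^+$, $g\in H(\bF)$ and $g^{-1}t^\lambda\in\overline{\Gr}{}^\lambda_\bG$, then $g\in H(\bO)$.

\textup{(4)} For $\lambda\in\Lambda^+$ the stabilizer of $t^\lambda$ in $H(\bF)$ is connected. It is pro-unipotent if $\lambda$ is strictly dominant.
\end{lemma}

\begin{proof}
(1) Consider the spherical $L\times Q$-variety $X=L$. By~\cite{LV,GN}, the $(L\times Q)(\bO)$-orbits in $X(\bF)$ are represented by the $t^\lambda$ with $\lambda$ in the valuation cone. By~\cite{K1,K2}, this cone is the chamber of the little Weyl group $W_X$ containing the dominant chamber, and $\BC[T^*X]^{L\times Q}=\BC[\mathfrak t^*]^{W_X}$. The left side equals $\BC[\fl]^Q$. So (B) says that $W_X$ is the whole Weyl group of $L\times Q$, which proves the first claim.

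For $l\in L(\bF)$, the character $\chi$ is trivial on $lU(\bO)l^{-1}$ if and only if
\begin{equation}\label{relevance}
\Ad(l^{-1})e\in\fg(\bO).
\end{equation}
For $l=x_\lambda$ this means that $\langle\beta,\lambda'\rangle\geq0$ whenever $(e,\fg_\beta)\ne0$. All such roots $\beta$ are positive. We must show that every simple root $\beta$ outside $L$ is among them. The line $\fg_\beta\subset\fg_1$ is stable under $B\cap L$, and $Q\,(B\cap L)$ is dense in $L$. So $(e,\fg_\beta)=0$ would imply $(\Ad(L)e,\fg_\beta)=0$. But $\Ad(L)e$ is dense in $\fg_{-1}$.

(2) Take the set of $g$ such that $\varphi_\omega(gE_\omega(\bO))\subset t^{-\langle\omega,\lambda\rangle}\bO$ for all $\omega\in\Gamma$. For $g=t^\mu$ with $\mu$ dominant, the left side is $t^{-\langle\omega,\mu\rangle}\bO$.

(3) By quasi-affineness, there is a strictly dominant $\omega\in\Gamma$ such that $y\mapsto\varphi_\omega(yv_\omega)$ vanishes exactly outside $HB$. Write $g=ut^\nu y^{-1}$ with $u\in[B,B](\bF)$ and $y\in\bG(\bO)$. The hypothesis implies that $\lambda-\nu$ is a weight of $V_\lambda$, so $\nu$ is a sum of positive coroots. On the other hand,
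\[t^{-\langle\omega,\nu\rangle}\varphi_\omega(v_\omega)=\varphi_\omega(gyv_\omega)=\varphi_\omega(yv_\omega)\in\bO.\]
Hence $\nu=0$ and $\varphi_\omega(yv_\omega)$ is a unit. So $y\in H(\bO)B(\bO)$. Since $gy\in B(\bF)$ and $H\cap B=1$, we get $g\in H(\bO)$.

(4) By (3) the stabilizer lies in $H(\bO)$. So it is an extension of $H\cap P_\lambda$ by a pro-unipotent group, where $P_\lambda\supset B$ is the stabilizer of $t^\lambda$ in $\bG$. The group $H\cap P_\lambda$ embeds as an open subset of $P_\lambda/B$.
\end{proof}

For $\lambda\in\Lambda^+$ and $n\gg0$ put $O_\lambda=J_nx_\lambda=Q(\bO)U_nx_\lambda$. Call $\lambda$ \emph{$k$-relevant} if the twisting is trivial on the stabilizer of $x_\lambda$. Every dominant $\lambda$ is $\BC$-relevant. The conditions for $R,K,\oK$ coincide, and they hold for $\lambda=0$ and for strictly dominant $\lambda$.

If $\lambda$ is $k$-relevant, $O_\lambda$ carries a unique equivariant local system of rank one, which we place in the heart. Let $\Delta_\lambda$ and $\IC_\lambda$ be its $!$-extension and intermediate extension. By Lemma~\ref{exchange}, over a field they do not depend on $n\gg0$. The same is true of $\Delta_\lambda$ over $R$.

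\begin{prop}\label{simples}
Let $k$ be a field. The $\Delta_\lambda$, for $k$-relevant $\lambda$, generate $\CalD(k)$, and the $\IC_\lambda$ are the distinct simple objects of $\CP(k)$. If $\mu<\lambda$, the stalk and costalk of $\IC_\mu$ at $x_\lambda$ vanish. The cone of $\Delta_\lambda\to\IC_\lambda$ has only constituents $\IC_\mu$ with $\mu<\lambda$. If $\lambda$ is strictly dominant, then $\RHom(\Delta_\lambda,\IC_\lambda)=k$.
\end{prop}

\begin{proof}
Let $F\in\CalD_m$ be supported on a projective variety $Z$. The stalks of its image in $\CalD_n$ vanish outside $U_nZ$. The points of $Z$ can be written as $ul$, with $u$ and $l$ in bounded subsets of $U(\bF)$ and $\Gr_L$. For $n\gg0$, the group $U_n$ contains all these $u$ and the $U(\bF)$-stabilizers of all these $l$. By Lemma~\ref{orbits}(1) and \S\ref{kirillov}, the image of $F$ is then an iterated extension of $!$-extensions from finitely many orbits $O_\lambda$. Now apply Lemma~\ref{orbits}(2),(4).
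\end{proof}

\section{Fusion}\label{sec:fusion}

\subsection{Satake objects}
In this subsection $k=\BC$, so there is no twisting. By~\cite{MV}, the Satake category of $\bG$ with its geometric commutativity constraint is $\Rep(\bG^\vee,z)$. For $V=V'\boxtimes V''$, let $\Sat(V)$ be the convolution of the Satake sheaf of $V''$ on $\Gr_Q$, transported by inversion, with the Satake sheaf of $V'$ on $\Gr$. We place it at $0\in\BA^1$. A collection $(V_i)_{i\in I}$ gives in the same way a factorizable family $\Sat_I$ on $\Gr_I$. Put $\CS(V)=\Av\Sat(V)$ and $\CS_I=\Av\Sat_I$.

Call a family $\CF$ over $\BC^I$ \emph{locally acyclic} if $\CF_\Xi\otimes g_*M\to g_*(\CF_{\Xi'}\otimes M)$ is invertible for all semialgebraic maps $g\colon\Xi'\to\Xi$ over $\BC^I$ and all constructible $M$ on $\Xi'$. This holds for families that are locally products, and is preserved by smooth pullback and proper pushforward. So it holds for the Satake families.

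\begin{prop}\label{satake}
The families $\CS_I$ are locally acyclic. The object $\CS(V_\lambda)$ lies in $\CP(\BC)$, and is the direct sum of $\IC_\lambda$ and some $\IC_\mu$ with $\mu<\lambda$.
\end{prop}

\begin{proof}
Suppose first that $G^\vee$ acts trivially on the $V_i$, so that $\Sat_I$ is supported on some $Y\subset\Gr_{Q,I}$. Let $w$ span $\bigwedge^{\rm top}\fu$. The $Q$-module $\fu$ is self-dual, so $H$ fixes $w$. For $\bn\gg0$, the set $Z=J_\bn Y=U_\bn Y$ is therefore an affine space bundle of rank $d_\bn$ over $Y$. The family $\CS_I$ is the $!$-pullback of $\Sat_I$ to $Z$, placed on the graph of $\chi$ and extended by zero.

We claim that $\chi$ is nontrivial on the $C_\bn$-stabilizer of every point $g$ of $\overline Z\smallsetminus Z$. The section $g^{-1}w$ is regular on $\overline Z$. The locus where it is regular and nowhere zero is the affine Grassmannian of the stabilizer of $w$, and $Z$ is closed there. So $g^{-1}w$ has a zero at each boundary point $g$. By factorization it suffices to consider the single point $t=0$.

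Suppose $\chi$ is trivial on the stabilizer. Then $\Ad(g)\fg(\bO)$ meets
\[e+\fc_n^\perp=t^{-2n}\Ad(t^{-2n\gamma})\bigl(e+t^n\fg(\bO)\bigr).\]
By transversality of the Slodowy slice, every element of this set is $C_n$-conjugate to an element of $e+\mathfrak z_\fg(f)(\bF)\subset e+\fp(\bF)$. After moving $g$ by $C_n$ and writing $g=ul$, we therefore have~\eqref{relevance}. Taking the determinant of $(\ad\Ad(l^{-1})e)^{2j}\colon\fg_j\to\fg_{-j}$ gives $\det(l|\fg_j)^2\in\bO$ for $j>0$. Hence $g^{-1}w=\det(l|\fu)^{-1}w$ has no zero. This proves the claim.

By the claim, every equivariant object vanishes over $\overline Z\smallsetminus Z$. So local acyclicity can be checked on $Z$, where it is clear. Likewise $\CS(V'')$ is the intermediate extension of its restriction to $Z$, hence perverse and semisimple.

In general, $\Av$ commutes with right convolution by the Satake sheaves of $G$. Right convolution is a twisted product followed by a proper pushforward. It preserves local acyclicity, perversity~\cite[Theorem~1]{Ga}, and semisimplicity (by the decomposition theorem).

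By Lemma~\ref{orbits}(2), no $\IC_\mu$ with $\mu>\lambda$ occurs in $\CS(V_\lambda)$. By Lemma~\ref{orbits}(3), the fibre of the convolution map over $x_\lambda$ is one point, and it lies in the open stratum. So the stalk at $x_\lambda$ is one-dimensional.
\end{proof}

We will repeatedly use the following consequence.

\begin{lemma}\label{devissage}
Let $u$ be a morphism of exact functors in variables $F_i\in\CalD(k)$, with values in constructible complexes in the Kirillov model. Assume that $u$ is compatible with $\Av$ and with change of coefficients. If $u$ is invertible for $k=\BC$ and $F_i=\CS(V_i)$, then it is always invertible.
\end{lemma}

\begin{proof}
The summands of the $\CS(V)$ generate $\CalD(\BC)$, which settles $k=\BC$. Nakayama's lemma, applied to the cone of $u$, gives $k=R$. The categories $\CalD(K)$ and $\CalD(\oK)$ are generated by the $\Delta_\lambda$, which are defined over $R$.
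\end{proof}

\subsection{The braided structure}\label{fusion}
Let $\FM_I\to\BC^I$ be the real Fulton--MacPherson space~\cite{Si}. It is a manifold with corners whose interior is the configuration space; let $j$ be the inclusion of the interior. Its fibres $\mathsf F_I$ over $0$ form an operad equivalent to the little discs operad. Given $F_i\in\CalD_{n_i}$, factorization defines $\boxtimes F_i$ over the interior. Put
\[\widetilde F_I=j_*(\boxtimes_{i\in I}F_i)\in\CalD_\bn(\FM_I).\]
By Lemma~\ref{exchange} this is compatible with $\Av$. Define $F_1\star F_2$ as the fibre of $\widetilde F_{\{1,2\}}$ at the point of the circle $\mathsf F_{\{1,2\}}$ in the direction $x_1<x_2$. It is the usual complex of nearby cycles.

Call $F\in\CP(R)$ \emph{flat} if $\hbar$ is injective on it, and let $\CP^{\rm fl}$ be the category of flat objects. By Nakayama's lemma, an object of $\CalD(R)$ is flat if and only if its derived reduction $F_0\in\CalD(\BC)$ lies in $\CP(\BC)$.

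\begin{prop}\label{braided}
The product $\star$ makes $\CalD(k)$ a braided monoidal category with unit $\delta=\Delta_0$, and $\CS\colon\Rep(\bG^\vee,z)\to\CalD(\BC)$ is a braided functor. The product is $t$-exact over a field. Over $R$ it is right $t$-exact and preserves $\CP^{\rm fl}$. Moreover $\CP(K)=\CP^{\rm fl}[\hbar^{-1}]$.
\end{prop}

\begin{proof}
We need three facts.
\begin{enumerate}
\item $\widetilde F_I$ is locally constant along $\mathsf F_I$. That is, after pullback to a semialgebraic cube mapping to $\mathsf F_I$, the map from its pushforward along the cube to any fibre is invertible.
\item Let $I'\subset I$. Over the locus where only the points indexed by $I'$ may collide, the natural map $\widetilde F_{I'}\boxtimes(\boxtimes_{i\notin I'}F_i)\to\widetilde F_I$ is invertible.
\item The restriction of $\widetilde F_I$ to the face $\FM_{I/I'}\times\mathsf F_{I'}$ is the $*$-extension of its restriction over the interior of $\FM_{I/I'}$.
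\end{enumerate}
For $F_i=\CS(V_i)$, Proposition~\ref{satake} shows that $\widetilde F_I$ is the pullback of $\CS_I$, and then all three follow from factorization and local acyclicity. Lemma~\ref{devissage} gives them in general.

By (1) we get local systems of functors on the spaces $\mathsf F_I$. By (2) and (3) they are compatible with operadic composition. These compatibilities are associative, because factorization and the adjunction maps are transitive. Thus the fundamental groupoids of the $\mathsf F_I$ act on $\CalD(k)$, which gives the associativity and the braiding. On Satake objects this is the construction of the constraints in the Satake category, so $\CS$ is braided.

For the unit, put $F$ at the point $x_2$, with no modification at $x_1$, and average over $U_\bn$. The resulting family over $\BC^2$ is $\delta\boxtimes F$ off the diagonal and $F$ on it. This gives a morphism $F\to\delta\star F$. For $F=\CS(V)$ the family is $\CS_{\{1,2\}}$, so the morphism is always invertible by Lemma~\ref{devissage}.

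Exactness over $\BC$ follows from $\CS(V)\star\CS(W)=\CS(V\otimes W)$. The assertions over $R$ follow by Nakayama's lemma. The functor $\CalD(R)[\hbar^{-1}]\to\CalD(K)$ is $t$-exact and fully faithful, and its image contains the $\Delta_\lambda$. So it is an equivalence. Taking ${}^pH^0$ and dividing by torsion, we see that every object of $\CP(K)$ has a flat model. This gives exactness over $K$ and $\oK$.
\end{proof}

Over $\BC$ the object $\delta=\CS(V_0)$ is semisimple with scalar endomorphisms, so it is simple. Hence $\delta$ is flat over $R$, and equals $\IC_0$ over any field. The product and its constraints are built from the six operations, so they are exact functors and transformations of dg categories.

\subsection{Rigidity and monodromy}

\begin{prop}\label{rigid}
The categories $\CP(\BC)$ and $\CP^{\rm fl}$ are rigid.
\end{prop}

\begin{proof}
An object $F$ has a dual if and only if $\RHom(F\star-,\delta)$ is represented by an object $D$, and the resulting maps
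\begin{equation}\label{projection}
\RHom(M,D\star N)\to\RHom(F\star M,N)
\end{equation}
are invertible. These conditions pass to cones and summands, and they hold for $F=\CS(V)$. So they hold in $\CalD(\BC)$, and duality preserves $\CP(\BC)$.

Let $F$ be flat. By adjunction, $\RHom(F\star-,\delta/\hbar)$ is represented by $D_1=F_0^\vee$. Hence $\RHom(F\star-,\delta/\hbar^m)$ is represented by an iterated extension $D_m$ of copies of $D_1$. All the $D_m$ lie in one category $\CalD_n$, with a common stratification and amplitude. Their homotopy limit $D$ has $\hbar$-complete stalks and reduction $D_1$, so it is constructible and flat. The complexes $\RHom$ have finitely generated cohomology over $R$ in each degree. Therefore $D$ represents $\RHom(F\star-,\delta)$. The map~\eqref{projection} is invertible modulo $\hbar$, hence invertible.
\end{proof}

\begin{lemma}\label{monodromy}
For $K$-relevant $\lambda,\mu$, the stalk of $\IC_\lambda\star\IC_\mu\in\CP(K)$ at $x_{\lambda+\mu}$ is one-dimensional. The squared braiding acts on it by $e^{\hbar\kappa(\lambda,\mu)}$.
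\end{lemma}

\begin{proof}
Let $s$ be the section of $\Gr_{\{1,2\}}$ corresponding to $(t-x_1)^\lambda(t-x_2)^\mu$. Consider the map
\[s^*j_*(F_1\boxtimes F_2)\to j_*s^*(F_1\boxtimes F_2).\]
First let $F_1=\CS(V_\nu)$ and $F_2=\CS(V_{\nu'})$, with $\nu\leq\lambda$ and $\nu'\leq\mu$. Then $s^*\CS_{\{1,2\}}$ vanishes unless $(\nu,\nu')=(\lambda,\mu)$. In that case it is constant of rank one, by Lemma~\ref{orbits}(3) applied to $\lambda$, $\mu$ and $\lambda+\mu$. So the map is invertible.

As in Lemma~\ref{devissage}, it is then invertible for flat models of $\IC_\lambda$ and $\IC_\mu$. For these, $s^*(F_1\boxtimes F_2)$ is constant of rank one in the trivialization given by factorization. So its monodromy is $e^{\hbar\kappa(\lambda,\mu)}$.
\end{proof}

\section{The dual supergroup}\label{sec:super}

\subsection{Symmetrization}\label{symmetrization}
Since $\CS$ is braided, the pure braid group acts trivially on any product of simple objects of $\CP(\BC)$. So its augmentation ideal acts nilpotently on any product of objects of $\CP(\BC)$. It follows that this ideal acts topologically nilpotently on any product $F$ of flat objects. Here $\End F$ is a finite $R$-module. Thus the action of parenthesized braids on $\CP(\BC)$ and $\CP^{\rm fl}$ extends to the pro-unipotent completion.

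The Knizhnik--Zamolodchikov associator $\Phi$ identifies completed parenthesized braids with completed parenthesized chord diagrams, compatibly with all operations~\cite{D2,BN}. We obtain, on the same bifunctor $\star$, a \emph{symmetric} monoidal structure with symmetry $\sigma$. We also obtain a symmetric, topologically nilpotent natural endomorphism $\Omega$ of $F_1\star F_2$ with $\Omega_{12,3}=\Omega_{13}+\Omega_{23}$. The original braiding is $\sigma e^{\Omega/2}$, and the original associativity differs from the new one by $\Phi(\Omega_{12},\Omega_{23})$. All this is compatible with reduction modulo $\hbar$, and passes to $\CP(K)$.

The new structure is still rigid. Indeed, filter $F_0$ by its socle filtration and $F_0^\vee$ dually. Evaluation and coevaluation respect these filtrations, and $\Phi$ is the identity on the associated graded objects. So the two zigzag compositions remain invertible modulo $\hbar$, hence invertible.

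In \S\S\ref{levelzero}--\ref{evenpart} we use the symmetric structure. For a $T^\vee$-module $M$, its \emph{top weight} is its largest weight in our total order, and $M[\lambda]$ denotes a weight space.

\subsection{Level zero}\label{levelzero}

\begin{prop}\label{zero}
We have $\CS(V_\lambda)=\IC_\lambda$. There is an exact faithful symmetric tensor functor $\omega_0\colon\CP(\BC)\to\Rep(\bG^\vee,z)$ with $\omega_0(\IC_\lambda)=V_\lambda$.
\end{prop}

\begin{proof}
Each $\CS(V)$ is killed by some Schur functor, hence so is each object of $\CP(\BC)$. By Deligne's theorem~\cite{De}, $\CP(\BC)=\Rep(\sG_0,z)$ for an affine supergroup scheme $\sG_0$. The semisimple objects are the summands of the $\CS(V)$. They form a tensor subcategory, which corresponds to a quotient $S$ of $\sG_0$. The functor $\CS$ embeds $S$ in $\bG^\vee$ as a reductive subgroup.

By Proposition~\ref{satake}, restriction of virtual characters from $\bG^\vee$ to $S$ is injective. So $S$ has dense image in $\bG^\vee/\!\!/\bG^\vee$ and contains a maximal torus. We may assume that it contains $T^\vee$. As $\IC_\mu$ is a summand of $V_\mu|_S$, its weights are at most $\mu$. Proposition~\ref{satake} then shows that $\IC_\lambda$ has top weight $\lambda$.

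An irreducible representation of $\pi_0(S)$ has top weight $0$, so it is trivial. Thus $S$ is connected, and has the same maximal torus and the same dominant cone as $\bG^\vee$. Hence $S=\bG^\vee$.

The kernel of $\sG_0\to\bG^\vee$ acts trivially on all simple modules, so it is pro-unipotent. The Levi decomposition of the even part of $\sG_0$ gives a splitting, whose image contains $z$. Let $\omega_0$ be the restriction along it.
\end{proof}

\subsection{Lifting the fibre functor}
The next argument adapts Drinfeld's removal of a symmetric associator by twists~\cite[\S3]{D1}.

\begin{prop}\label{lift}
There is an exact symmetric tensor functor $\omega$ from $\CP^{\rm fl}$ to the $R$-free representations of $(\bG^\vee,z)$ such that $\omega(F)/\hbar=\omega_0(F_0)$.
\end{prop}

\begin{proof}
Let $\CA\subset\CP(R)$ consist of the torsion quotients of flat objects. It is closed under sums and subquotients, and its objects have finite length. The objects of $\CA$ killed by $\hbar$ form a rigid tensor subcategory $\CA_0\subset\CP(\BC)$. So $\CA_0=\Rep(\sG_0',z)$ for a quotient $\sG_0'$ of $\sG_0$.

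\emph{The functor.} The functor to vector spaces underlying $\omega_0|_{\CA_0}$ is represented by a projective pro-object of $\CA_0$. Its projective cover in the pro-category of $\CA$ represents an exact functor $\omega$ from $\CA$ to $R$-modules extending $\omega_0$. By lifting idempotents, the homomorphism $\prod_\lambda\End V_\lambda\to\End(\omega_0)=\End(\omega)/\hbar$ lifts to $\End(\omega)$. So $\omega$ takes values in $\bG^\vee$-modules. For flat $F$ put $\omega(F)=\varprojlim\omega(F/\hbar^m)$. This is a free $R$-module.

Let $\Psi$ be a right exact $R$-multilinear functor from $\CA^r$ to modules of finite length. By the Yoneda lemma, morphisms $\omega^{\otimes r}\to\Psi$ are the elements of the value of $\Psi$ on the representing pro-object. By right exactness,
\begin{equation}\label{yoneda}
\Hom(\omega^{\otimes r},\Psi)\to\Hom(\omega_0^{\otimes r},\Psi|_{\CA_0^r})\quad\text{is surjective.}
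\end{equation}
Since $\bG^\vee$ is reductive, the same holds for equivariant morphisms. Apply this to $\Psi(F,F')=\omega({}^pH^0(F\star F'))$. The tensor structure of $\omega_0$ lifts to an equivariant morphism
\[\theta\colon\omega(F)\otimes_R\omega(F')\to\omega(F\star F')\]
for flat $F,F'$. It is invertible by Nakayama's lemma.

\emph{The constraints.} Suppose $\theta$ is symmetric and associative modulo $\hbar^m$. Replacing $\theta$ by its average with its conjugate under the symmetry, we make it symmetric. Its associativity defect is then $1+\hbar^m\phi$, where $\phi$ is an equivariant endomorphism of $\omega^{\otimes3}$ on flat objects. Every object of $\CA$ has a presentation by flat objects, so $\phi$ induces an endomorphism $\phi_0$ of $\omega_0^{\otimes3}$ on $\CA_0$.

The spaces $\End(\omega_0^{\otimes r})=(\BC[\sG_0']^{\otimes r})^*$ form the Hochschild complex of $\BC[\sG_0']$ with coefficients in $\BC$. The pentagon axiom says that $\phi_0$ is a cocycle. The hexagon axiom says that it vanishes on shuffles. So $\phi_0$ is a Harrison $3$-cocycle.

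In characteristic zero, the Harrison homology of a smooth commutative algebra vanishes in degrees greater than one~\cite[\S4.5]{Lo}, and the same proof applies to superalgebras. This passes to the filtered colimit $\BC[\sG_0']$ and then to the dual complex. So $\phi_0$ is the coboundary of a symmetric $2$-cochain, which may be taken $\bG^\vee$-invariant. Lift it to a symmetric $\eta$ by~\eqref{yoneda}. For a suitable sign, $\theta(1\pm\hbar^m\eta)$ is symmetric and associative modulo $\hbar^{m+1}$. These corrections converge.
\end{proof}

Invert $\hbar$ and extend scalars to $\oK$. Tannaka duality gives
\[\CP(\oK)=\Rep(\sG,z)\]
for an affine supergroup scheme $\sG$ over $\oK$, with a homomorphism $\bG^\vee\to\sG$. The reduction of a flat model of $\IC_\lambda$ is supported on $\overline O_\lambda$ and has rank one on $O_\lambda$. So the $\sG$-module $\IC_\lambda$ has top weight $\lambda$, with multiplicity one. Since all strictly dominant $\lambda$ occur, $\bG^\vee\to\sG$ is an embedding.

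\subsection{The even part}\label{evenpart}

\begin{prop}\label{recognition}
The supergroup $\sG$ is of finite type and its even part is $\bG^\vee$. The endomorphism $\Omega$ is given by a nondegenerate invariant tensor in $S^2\sg$, where $\sg=\operatorname{Lie}\sG$, with Cartan component $\hbar\kappa$.
\end{prop}

\begin{proof}
Let $\sG'$ be a sufficiently large finite type quotient of $\sG$, with Lie superalgebra $\sg'$ and even part $G'\supset\bG^\vee$. Put $\fr=\operatorname{Lie}\bG^\vee$. Since $z\in T^\vee$ acts on $\sg'_{\bar1}$ by $-1$, the module $\sg'_{\bar1}$ has no zero weight. An irreducible representation of $\pi_0(G')$ is a simple object of top weight $0$. So it is $\IC_0$, and $G'$ is connected. Let $Z$ be the centralizer of $T^\vee$ in $G'$.

\emph{Step 1. If a $G'$-module $E$ has top weight $\lambda$, then $Z$ acts on $E[\lambda]$ by a character depending only on $\lambda$.}

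First let $M\in\CP(\oK)$ have top weight $\lambda$. Then $O_\lambda$ is open in its support, and $M|_{O_\lambda}$ is a multiple of the rank one local system. Adjunction gives a map ${}^pH^0(\Delta_\lambda)^{\oplus m}\to M$ whose kernel and cokernel have smaller top weights. So $M[\lambda]$ is a multiple of the line ${}^pH^0(\Delta_\lambda)[\lambda]$. Centralizers of $T^\vee$ surject onto one another in the system of quotients of $\sG$. Hence the claim holds for $\sG'$-modules.

For a $G'$-module $E$, consider $\Ind E=U(\sg')\otimes_{U(\sg'_{\bar0})}E$. It is a $\sG'$-module, by the theory of Harish-Chandra pairs~\cite{Ma}. As a $G'$-module it is $\bigwedge\sg'_{\bar1}\otimes E$, and the top weight space of $\bigwedge\sg'_{\bar1}$ is a line. The claim for $E$ follows.

\emph{Step 2. $\bG^\vee$ is a Levi factor of $G'$.}

Let $G''\supset\bG^\vee$ be a Levi factor and $T''\supset T^\vee$ a maximal torus. Choose positive roots compatibly with our order. By Step~1, a dominant weight of $G''$ is determined by its restriction to $T^\vee$. So $T''=T^\vee$. It follows that $G''$ does not depend on $\sG'$, because a normal subgroup of $G''$ meeting $T^\vee$ trivially is trivial. Every strictly dominant $\lambda$ is the top weight of a $\sG$-module, so it is dominant for $G''$. Thus $G''$ and $\bG^\vee$ have the same dominant chamber, and they coincide. Write $G'=\bG^\vee\ltimes N$ with $N$ unipotent.

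\emph{Step 3. $N=1$.}

On $\sG'$-modules, $\Omega$ is a derivation in each variable. So it is given by an even invariant tensor in $S^2\sg'$. Let $\overline\Omega\in S^2\fr$ be the image of its component in $S^2\sg'_{\bar0}$. On a product of top weight spaces only the components of weight $(0,0)$ act, and $\fn^{T^\vee}$ acts by zero by Step~1. By Lemma~\ref{monodromy} and topological nilpotence, the Cartan component of $\overline\Omega$ is $\hbar\kappa$. So the invariant tensor $\overline\Omega$ is nondegenerate.

Take $y\in\fn$ and project the identity $[y,\Omega]=0$ to $\fr\otimes\fn/[\fn,\fn]$. We get $(1\otimes\ad y)\overline\Omega=0$ there, so $[\fr,\fn]\subset[\fn,\fn]$. By complete reducibility, $\fr$ centralizes $\fn$. Hence $G'=\bG^\vee\times N$ and $N\subset Z$. Step~1, applied to a faithful $N$-module, gives $N=1$.

\emph{Step 4. Nondegeneracy and finite type.}

Write $\Omega=\overline\Omega+\Omega_1$ with $\Omega_1\in\sg'_{\bar1}\otimes\sg'_{\bar1}$. For odd $y$, the component of $[y,\Omega]=0$ in $\fr\otimes\sg'_{\bar1}$ is
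\[(1\otimes\ad y)\overline\Omega+(\ad y\otimes1)\Omega_1=0.\]
So the image of $\Omega_1\colon\sg'^*_{\bar1}\to\sg'_{\bar1}$ contains $[\fr,\sg'_{\bar1}]=\sg'_{\bar1}$. Thus $\Omega$ is nondegenerate, and $\sg'$ has a nondegenerate invariant form.

A purely odd ideal $\fk\subset\sg'$ satisfies $([\fr,\fk],\sg'_{\bar1})=(\fr,[\fk,\sg'_{\bar1}])=0$. So $[\fr,\fk]=0$, and hence $\fk=0$. All large quotients $\sG'$ have the same even part, so the maps between them are isomorphisms.
\end{proof}

\subsection{Identification of the superalgebra}\label{naming}

\begin{prop}
The Lie superalgebra $\sg$ is the one given in Table~\ref{tab}.
\end{prop}

\begin{proof}
A nonzero weight $\lambda=(0,\lambda'')$ is never $K$-relevant. Indeed, the maximal torus of $Q$ fixes $x_\lambda$ and acts on the twisting through $\pm\kappa_G(\lambda'',-)\neq0$. In row 4 the same holds for any nonzero $\lambda$ supported on one of the three simple factors, since $H\cap P_\lambda$ is then a Borel subgroup of $Q$.

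Consequently, no direct summand of $\sg$ has a nonzero even part contained in $\fq^\vee$ or, in row 4, in a single factor. Otherwise a module induced within that summand would have a simple constituent whose top weight is of the excluded form.

The centre of $\sg$ lies in the centre of $\fq^\vee$, which is nondegenerate and of dimension at most one. So it is a direct summand, and hence zero.

A minimal ideal $\fk$ is either nondegenerate, and then it is a simple direct summand, or isotropic, and then it is abelian. In the second case $\fk_{\bar0}$ is central in $\fr$. It acts on $\sg$ semisimply and with square zero, so it is central in $\sg$ and vanishes. Then $\fk=0$ by Step~4 above. Thus $\sg$ is a direct sum of simple ideals. By the previous paragraphs it is simple.

By Kac's classification~\cite{Kac}, a simple Lie superalgebra with nonzero odd part, reductive even part and a nondegenerate even invariant form is one of $\fsl(a|b)$, $\mathfrak{psl}(a|a)$, $\osp(a|2b)$, $D(2,1;\alpha)$, $\mathfrak f(4)$, $\fg(3)$. In rows 1--3 the even part $\fg^\vee\oplus\fq^\vee$ singles out one of them up to isomorphism. In row 4 it gives $D(2,1;\alpha)$. The squared lengths of the three even roots are proportional to $a_1,a_2,-a_1-a_2$, so $\alpha=a_2/a_1$.

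In row 5 the candidates are $\mathfrak f(4)$ and $\osp(7|2)$. The ratio of the squared length of the root of $\fsl_2$ to that of a short root of $\fso_7$ is $-3$ for the first and $-4$ for the second. For $\kappa$ it is $-3$, because $\BC^6|_\fq$ is the sum of three copies of $\BC^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
The supergroup $\sG$ is defined over $\BC$, and $\Omega$ is $\hbar$ times its Casimir tensor. By \S\ref{symmetrization}, the category $(\CP(\oK),\star)$ with its original constraints is $\Rep(\sG,z)$ with associator $\Phi(\Omega_{12},\Omega_{23})$ and braiding $\sigma e^{\Omega/2}$.

We now use Geer's theorem~\cite{Ge}, in the form given in~\cite[\S2.4]{LZZ}. The Drinfeld--Jimbo superalgebra over $R$ is isomorphic, as a quasitriangular quasi-Hopf superalgebra, to a twist of $(U(\sg)[\![\hbar]\!],\Phi,e^{\Omega/2})$. The isomorphism is the identity on the Cartan subalgebra. So the categories of $\Lambda$-graded lattices over $R'=\BC[\![\hbar^{1/r}]\!]$ are braided equivalent for every $r$.

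It remains to see that all modules over $\oK$ have lattices. For $\sG$ this follows from local finiteness of comodules. For $U_q(\sg)$, apply all monomials in the raising generators, and then all monomials in the lowering generators, to a weight basis. Only finitely many of the resulting vectors are nonzero. For a suitable $r$, their $R'$-span is a stable lattice.
\end{proof}

\subsection{The derived category}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Write $\CP=\CP(\oK)$; all $\Hom$ spaces are taken in $\CalD(\oK)$. The modules $\Ind V_\lambda$ are projective generators of $\CP$. By rigidity, the projective objects are also the injective ones, and they form a tensor ideal closed under duality. So $D^b\CP\to\CalD(\oK)$ is an equivalence provided that
\begin{equation}\label{vanishing}
\Hom(\delta,\Pi[i])=0\quad\text{for all $i>0$ and all projective }\Pi.
\end{equation}
For a given $i$, this statement also implies $\Hom(\Pi,M[i])=0$ for all $M\in\CP$. It holds for $i=1$, and we argue by induction. Let $i\geq2$ and suppose that $\zeta\colon\delta\to\Pi[i]$ is nonzero. We may assume that the Casimir element has a single eigenvalue $c_\Pi$ on $\Pi$.

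The Casimir element acts on $\IC_\lambda$ by $c(\lambda)=\kappa(\lambda,\lambda+2\rho_\sg)$. The top weights of the constituents of $\Ind V_\lambda$ and $\Ind V_\lambda\otimes\Pi$ lie in $\lambda+\Sigma$, for a finite set $\Sigma$ independent of $\lambda$. Since $\kappa$ is nondegenerate, there is a strictly dominant $\lambda$ such that
\[c(\lambda+\nu)-c(\lambda)\notin\{0,c_\Pi\}\quad\text{for all }\nu\in\Sigma\smallsetminus\{0\}.\]
The generalized $c(\lambda)$-eigenspace of $\Ind V_\lambda$ is then a nonzero projective object whose only constituent is $\IC_\lambda$. The object $\IC_\lambda$ has no self-extensions, because the stabilizer of $x_\lambda$ is connected. So $\IC_\lambda$ is projective.

The embedding $\Pi\to\IC_\lambda^\vee\star\IC_\lambda\star\Pi$ splits, so $\IC_\lambda\star\,\zeta\neq0$. By naturality, the squared braiding $e^\Omega$ of $\IC_\lambda\star\Pi$ fixes $\IC_\lambda\star\,\zeta$. Hence this morphism factors through the generalized kernel of $\Omega$. On that kernel the Casimir element has eigenvalue $c(\lambda)+c_\Pi$, so its only possible constituent is $\IC_\lambda$. We conclude that $\Hom(\IC_\lambda,\IC_\lambda[i])\neq0$.

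Now consider the triangle $M\to\Delta_\lambda\to\IC_\lambda$. The complex $M$ lies in degrees $\leq0$, and its constituents are $\IC_\mu$ with $\mu<\lambda$. For these $\mu$ we have $\RHom(\Delta_\lambda,\IC_\mu)=0$. By the induction hypothesis,
\[\Hom(M,\IC_\mu[m-1])=\Hom(\IC_\lambda,\IC_\mu[m])=0\qquad(0<m<i).\]
So $M$ lies in degrees $\leq1-i$. In the exact sequence
\[\Hom(M,\IC_\lambda[i-1])\to\Hom(\IC_\lambda,\IC_\lambda[i])\to\Hom(\Delta_\lambda,\IC_\lambda[i]),\]
the first term is $\Hom({}^pH^{1-i}M,\IC_\lambda)=0$. The last term vanishes by Proposition~\ref{simples}. This contradiction proves~\eqref{vanishing}.

Finally, exact dg functors on $D^b\CP$, and morphisms between them, are determined by their restrictions to $\CP$. So the equivalence respects $\star$ and its constraints.
\end{proof}

\end{document}
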